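\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\thesubsection}{\arabic{subsection}}
\numberwithin{equation}{subsection}

\title[Widom sets and quasianalyticity]
{Widom sets and the Denjoy--Carleman theorem\\ for an arbitrary spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Carleman class of tempered functions with spectrum in an unbounded closed set $E$ is quasianalytic if and only if $E$ lies in a Widom set on which the logarithmic integral diverges. The same test decides the Bernstein problem for log-convex weights on every such $E$, up to a sharp logarithmic factor. For separated sets this factor disappears.
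\end{abstract}
\maketitle

\subsection{Quasianalytic classes and Widom sets.}

Two known theorems are our point of departure. Let $M_0=1$, let the positive ratios $r_n=M_n/M_{n-1}$ be non-decreasing and tend to infinity, and put $T(x)=\sup_n|x|^n/M_n$. A class of smooth functions is \emph{quasianalytic} if no non-zero member vanishes at a point together with all its derivatives.

\begin{tha}{\rm (Denjoy--Carleman, see \cite[Chapter IV]{Koo})}
The class of functions on an interval with $|\phi^{(n)}|\le CA^nM_n$ is quasianalytic if and only if $\sum 1/r_n=\infty$, that is,
$$
\int_\R\frac{\log T(x)}{1+x^2}\,dx=\infty .
$$
Otherwise it contains non-zero functions $\phi\ge0$ with arbitrarily small support.
\end{tha}

Mandelbrojt \cite{Man} found that larger classes become quasianalytic when the spectrum is confined to a sparse set $E$; see also \cite{LL}. The dual question is the Bernstein problem on $E$. A \emph{log-convex weight} is an even function $W:\R\to[1,\infty)$, non-decreasing on $[0,\infty)$, such that $\log W(e^t)$ is convex and $\log W(e^t)/t\to\infty$ as $t\to\infty$. Let $C_E(W)$ be the space of continuous functions $f$ on $E$ with $f/W\to0$ at infinity, normed by $\sup_E|f|/W$. We write $\omega_E$ for the harmonic measure of $\C\setminus E$ at $i$.

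\begin{thb}{\rm (Levin \cite{Lev}, as stated by Borichev and Sodin \cite{BS})}
Let $E$ be a union of disjoint closed intervals $I_m$ tending to infinity, with $|I_m|\ge c\dist(0,I_m)^{-M}$, and let $W$ be a log-convex weight. Then the polynomials are dense in $C_E(W)$ exactly when $\int\log W\,d\omega_E=\infty$.
\end{thb}

We look for the form that these theorems take on an arbitrary closed set. The measure $\omega_E$ cannot give the answer. Examples in \cite{BS} show that it fails in both directions when the intervals are too short. The set $\Z$ has no harmonic measure at all, and yet behaves like $\R$ (Koosis \cite{Koo66}). Regularly distributed sequences are treated in \cite{BS98}. The criteria of de~Branges \cite{deB} and Poltoratski \cite{Pol} apply to every set, but require finding the zeros of an extremal entire function. We shall see that the answer is given by the harmonic measures of the \emph{Widom sets containing $E$}.

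Throughout, $E\subset\R$ is closed and unbounded, $z=x+iy$, and $\br z=2+|z|$. The \emph{gaps} of a closed set $F\subset\R$ are the components of $\R\setminus F$. If $F$ has positive capacity, let $G_F(z,\zeta)$ be the Green function of $\C\setminus F$ (of each half-plane if $F=\R$). We extend it subharmonically in $z\ne\zeta$, so that it vanishes quasi-everywhere (q.e.) on $F$. Put
$$
G_F(z)=\tfrac12\bigl(G_F(z,i)+G_F(z,-i)\bigr),\qquad
\PW(F)=\sum_{I\text{ a gap of }F}\ \sup_I G_F .
$$
We call $F$ a \emph{Widom set} if $\PW(F)<\infty$. For regular sets this is the usual Parreau--Widom condition \cite{Wid}. We do not require regularity; in particular, isolated points are allowed and contribute to the sum (compare \cite{AZ}).

Let $\mathcal C_E\{M_n\}$ be the class of smooth functions $\phi$ on $\R$ whose spectrum, in the sense of tempered distributions, lies in $E$, and such that
$$
|\phi^{(n)}(t)|\le CA^nM_n(1+|t|)^N,\qquad n\ge0,\ t\in\R,
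$$
with $C,A,N$ depending on $\phi$. Here is our main result.

\begin{thm}\label{DC}
The class $\mathcal C_E\{M_n\}$ is quasianalytic if and only if there is a Widom set $F\supset E$ such that
$$
\int\log T\,d\omega_F=\infty,\qquad\text{equivalently,}\qquad
\sum_{r_n\ge4}G_F(ir_n)=\infty .
$$
\end{thm}

The function $G_F$ decreases as $F$ grows. So if $E$ is itself a Widom set, only $F=E$ has to be tested, as in Theorems A and B.

Theorem \ref{DC} follows from a statement on harmonic majorants. Put $q(z)=(1+|z|^2)/|y|\ge2$.

\begin{thm}\label{core}
Let $w:\C\to\R$ be continuous and subharmonic, and let its Riesz measure $\mu$ satisfy $\int\br z^{-2}d\mu<\infty$. The following are equivalent.
\begin{itemize}
\item[(a)] For every Widom set $F\supset E$, the function $w$ has a harmonic majorant in $\C\setminus F$.
\item[(b)] For some $K>0$ there is a subharmonic function $U\ge w$ in $\C$ whose Riesz measure is supported by $\R$ and gives mass at most $K$ to each gap of $E$.
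\item[(c)] For some $N$ there is an entire function $B$, with all zeros in $E$, such that $|1/B|\le e^{-w}q^N$.
\item[(d)] For some $N$ there is a function $f$, analytic in $\C\setminus E$ and not identically zero in either half-plane, such that $|f|\le e^{-w}q^N$.
\end{itemize}
\end{thm}

Several ideas in the proof have been used before. Testing the existence of majorants against harmonic measures goes back to Koosis \cite{Koo} and Khabibullin \cite{Kha}. The sweeping in Lemma \ref{sweep} is a variant of partial balayage \cite{GS} and of the divisible sandpile \cite{LP}. Rounding a counting function to get an entire function is classical. Widom's sum was used to control one zero in each gap by Sodin and Yuditskii \cite{SY97} and by Christiansen, Simon and Zinchenko \cite{CSZ}.

We recall some potential theory (see \cite{AG}). For a positive measure $\tau$ put $G_F\tau=\int_{\C\setminus F}G_F(\cdot,\zeta)\,d\tau(\zeta)$, and let $\tau^F$ be the balayage of $\tau$ onto $F$. Then $\Delta G_F\tau=2\pi(\tau^F-\tau)$. Clearly,
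\begin{equation}\label{gapmass}
G_F\tau(\pm i)\le K\,\PW(F)
\end{equation}
if $\tau$ is supported by $\R$ and has mass at most $K$ on each gap of $F$.

If $v\ge0$ is subharmonic in a disc or an annulus centered at $0$, and is harmonic off $\R$, then on every compact subset
\begin{equation}\label{loc}
v\le C\bigl(v(z_0)+v(\bar z_0)\bigr).
\end{equation}
Here $z_0$ is a fixed non-real point of the domain, and $C$ does not depend on $v$. Indeed, Harnack's inequality gives this bound with $C/|y|$, and $\sqrt v$ is at most a constant times its area means.

The measure $\mu$ does not charge polar sets, and $w$ has a harmonic majorant in $\C\setminus F$ if and only if
$$
a(F)\stackrel{\rm def}=\int G_F\,d\mu<\infty .
$$
The least such majorant is $w+G_F\mu$. By \eqref{loc}, applied to $G_F(\cdot,\zeta)$ for large $\zeta$, it extends to a subharmonic function in $\C$ with Riesz measure $\mu^F$.

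The next three lemmas are proved in Section 3. We write $g_F(r)$ for the mean of $G_F$ over $|z|=r$.

\begin{lem}\label{green}
Let $F$ be an unbounded Widom set.

{\rm(i)} For $r\ge4$ we have $g_F(r)=\int\log^+(|x|/r)\,d\omega_F(x)$ and, with absolute constants,
$$
g_F(r)\asymp g_F(2r)\asymp G_F(ir)\asymp\max_{|z|=r}G_F .
$$

{\rm(ii)} Let $\e>0$, and let $R$ be large enough. If $F'$ is closed and $F\cap[-R,R]\subset F'\subset F$, then $G_{F'}\le\e$ for $|z|\ge R$, and $G_{F'}\le G_F+\e$ everywhere.
\end{lem}

The \emph{core} $I^*$ of a gap $I$ of $E$ is its closed middle third with respect to the measure $dx/(1+x^2)$. It is a compact interval, even if $I$ is unbounded.

\begin{lem}\label{cores}
Let $F\supset E$ be a closed real set of positive capacity, and let $I$ be a gap of $E$. If $F\cap I=\emptyset$, then $\sup_IG_F\le3\min_{I^*}G_F$. If $F\cap I=I^*$, then $\sup_IG_F\le C\omega_F(I^*)$ with an absolute constant $C$.
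\end{lem}

\begin{lem}\label{aver}
Let $\Lambda\subset\R$ be non-empty and have no finite limit points. Let $c_\lambda>0$, $\sum_{\lambda\in\Lambda}c_\lambda<\infty$. There is a function $p$ such that
$$
p(z)\ge\log\max_{\lambda}\frac{c_\lambda}{2e|z-\lambda|},\qquad
\Delta p=2\pi\Bigl(\kappa-\sum_\lambda\delta_\lambda\Bigr),
$$
where $\kappa$ is a positive measure on $\R\setminus\Lambda$ with mass at most $1$ on each gap of $\Lambda$.
\end{lem}

Let $F^0$ be the union of $E$ and all the cores. A set is \emph{admissible} if it is obtained from $F^0$ by replacing finitely many cores by closed subintervals, which may be points or empty. An admissible set contains a core or a ray, so it has positive capacity. Since its Green function is bounded on $\R$, it is a Widom set by Lemma \ref{cores}.

\begin{lem}\label{sweep}
Let $F_0$ be admissible, $a(F_0)<\infty$, and $K>0$. Let $\mathcal A$ be a family of gaps of $E$ whose cores lie in $F_0$. There are distinct gaps $I_1,I_2,\ldots\in\mathcal A$ {\rm(}possibly finitely many, or none{\rm)} and positive measures $\sigma_n$ of mass $K$ on $I_n^*$ with the following properties, where $F_n=F_{n-1}\setminus I_n^*$.

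{\rm(i)} For every admissible $F\subset F_n$, we have $\sum_{j\le n}\int G_F\,d\sigma_j\le a(F)$.

{\rm(ii)} Suppose that the finite numbers
$$
v_n=a(F_n)-\sum_{j\le n}\int G_{F_n}\,d\sigma_j
$$
are bounded above. Then there is a subharmonic function $U\ge w$ whose Riesz measure is supported by $F_0$ and gives mass at most $K$ to each gap in $\mathcal A$.
\end{lem}

\begin{proof}
Enumerate $\mathcal A$. Start with $U_0=w+G_{F_0}\mu$ and its Riesz measure $\nu_0=\mu^{F_0}$. Given $U_{n-1}$ and $\nu_{n-1}$, let $I_n$ be the first gap in $\mathcal A$ with $\nu_{n-1}(I_n^*)>K$, and stop if there is none. Split $\nu_{n-1}|_{I_n^*}=\sigma_n+\tau_n$ into proportional parts, with $\sigma_n$ of mass $K$, and sweep out the excess:
$$
U_n=U_{n-1}+G_{F_n}\tau_n,\qquad \nu_n=\nu_{n-1}-\tau_n+\tau_n^{F_n}.
$$
Then $U_n\ge U_{n-1}\ge w$ is subharmonic. Its Riesz measure $\nu_n$ is the sum of $\sigma_1,\dots,\sigma_n$ and of a positive measure on $F_n$ which does not charge polar sets. In particular, no gap is chosen twice.

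For $F\subset F_j$ we have $\int G_F\,d\tau^{F_j}=\int(G_F-G_{F_j})\,d\tau$. We apply this to $\mu,\tau_1,\dots,\tau_n$ and get
$$
\tfrac12\sum_\pm(U_n-w)(\pm i)+\int G_F\,d\nu_n=a(F),\qquad F\subset F_n .
$$
This gives (i). With $F=F_n$, it shows that the first term equals $v_n$.

If the $v_n$ are bounded, then by \eqref{loc} the $U_n$ are locally bounded. They increase q.e.\ to a subharmonic function $U$, and $\nu_n$ converge weakly to its Riesz measure. For each $I\in\mathcal A$, whether it is chosen or not, eventually $\nu_n(I)\le K$. Since $I$ is open in $\R$, this inequality passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
(a)$\Rightarrow$(b). Suppose that (a) holds and (b) fails. We construct admissible sets $F^0\supset F^1\supset\cdots$ with $a(F^k)=A_k\stackrel{\rm def}=a(F^0)+k$, whose intersection is a Widom set. This will contradict (a). Denote by $\mathcal N_k$ the finite family of gaps of $E$ in which $F^k$ differs from $F^{k-1}$, and put $\mathcal N_0=\emptyset$, $R_0=0$.

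Given $F^{k-1}$, put $\e_k=2^{-k}/(1+\#\mathcal N_{k-1})$. Choose $R_k>R_{k-1}$ by Lemma \ref{green}(ii) for $F^{k-1}$ and $\e_k$, so large that all the gaps changed so far meet $[-R_k,R_k]$. Apply Lemma \ref{sweep} with $F_0=F^{k-1}$ and $K=3\cdot2^kA_k$, taking for $\mathcal A$ the gaps disjoint from $[-R_k,R_k]$.

The cores of the gaps outside $\mathcal A$ lie in a bounded set, on which any Riesz measure is finite. So bounded $v_n$ would give (b). Hence the numbers $a(F_n)\ge v_n$ are unbounded.

Let $n$ be the first index with $a(F_n)\ge A_k$. In $F_{n-1}$, shrink $I_n^*$ continuously to a point. Along any monotone sequence of parameters the Green functions converge q.e.\ to the Green function of the limiting set. They are dominated by $G_{F_n}\in L^1(\mu)$. Thus $a$ varies continuously from $a(F_{n-1})$ to $a(F_n)$, and we obtain an admissible set $F^k$ with
$$
F_n\subset F^k\subset F_{n-1},\qquad a(F^k)=A_k .
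$$
We use Lemmas \ref{cores} and \ref{sweep}(i) for $I_1,\dots,I_{n-1}$, and the choice of $R_k$ for $I_n$. This gives
$$
\sum_{I\in\mathcal N_k}\sup_IG_{F^k}\le\frac{3A_k}K+\e_k\le2^{1-k}.
$$

The set $F=\bigcap F^k$ contains $F^k\cap[-R_{k+1},R_{k+1}]$. Therefore $G_F\le G_{F^k}+\e_{k+1}$, and $\sum_{I\in\mathcal N_k}\sup_IG_F\le2^{2-k}$. By Lemma \ref{cores}, the sum of $\sup_IG_F$ over the gaps which are never changed is at most $C$. Each gap of $E$ contains at most two gaps of $F$, so $\PW(F)<\infty$. But $a(F)\ge A_k$ for all $k$, a contradiction.

\smallskip
(b)$\Rightarrow$(c). Let $n(t)$ be a distribution function of the Riesz measure of $U$. It is continuous, since $U\ge w$. Put $t^-=\sup\bigl(E\cap(-\infty,t]\bigr)$ and $n_1(t)=\lfloor n(t^-)\rfloor$; note that $n(-\infty)$ is finite if $E$ is bounded below. The function $n_1$ is integer-valued, non-decreasing and constant on the gaps of $E$. The difference $\xi=n_1-n$ satisfies $|\xi|\le K+1$. Set
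$$
H(z)=-\int_\R\xi(t)\,\frac{\partial}{\partial t}\log\frac{|z-t|}{|i-t|}\,dt .
$$
On $\R\cup\{\infty\}$ the logarithm has one maximum and one minimum, unless it is constant. Their difference is the hyperbolic distance $d$ between $i$ and $x+i|y|$, and $2\cosh d=q(z)$. Hence $|H|\le2(K+1)\log q$. Since $\Delta H=2\pi\,d\xi$, the function $U+H$ has Riesz measure $dn_1$. So it equals $\log|B|$ with $B$ entire, and (c) holds with $N=2(K+1)$.

\smallskip
(c)$\Rightarrow$(d). Take $f=1/B$.

\smallskip
(d)$\Rightarrow$(a). The function $u=\log|f|+w$ is subharmonic in $\C\setminus E$. The mean of $\log(1/|y|)$ over a circle of radius $\rho$ is at most $\log(2/\rho)$. Therefore
\begin{equation}\label{submean}
u(z)\le N\log\frac{C\br z^2}{\min(1,\dist(z,E))}.
\end{equation}

Let $F\supset E$ be a Widom set. Let $O$ be the union of those gaps of $F$ in which $G_F(x)>\br x^{-2}$ at some point, and let $\Lambda$ be the set of their finite endpoints. Since $\PW(F)<\infty$, the set $\Lambda$ has $O(r^2)$ points in $[-r,r]$. Put $\delta(x)=\min(1,\dist(x,O))$ and
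$$
X=\{x+iy:\ x\notin O,\ |y|\le\delta(x)\br x^{-2}\},\qquad D=\C\setminus X .
$$
We first find a majorant in $D$, and then compare $D$ with $\C\setminus F$.

Considering separately $x\in O$ and $x\notin O$, we see that
$$
\dist(z,F)\ge c\br z^{-2}\min(1,\dist(z,\Lambda)),\qquad z\in D .
$$
Take $p$ from Lemma \ref{aver} with $c_\lambda=\br\lambda^{-3}$, or $p=0$ if $\Lambda$ is empty. Then \eqref{submean} gives $u\le Np+C\log\br z$ in $D$. By \eqref{gapmass}, $p+G_F\kappa$ is a harmonic majorant of $p$ in $\C\setminus F$. The function $\log^+|z|$ also has one, since its Riesz measure has compact support. So $u$ has a harmonic majorant in $D$. The Riesz measure of $u$ dominates $\mu$ there, and hence $w$ has a harmonic majorant in $D$ as well. Thus, if $\Gamma$ is the sum of the Green functions of $D$ with poles at $\pm2i$, then
\begin{equation}\label{inD}
\int_D\Gamma\,d\mu<\infty .
\end{equation}

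The function $G_F$ is bounded on $\R$, and $G_F(t)\le\br t^{-2}$ q.e.\ on $\R\setminus O$. Off $\R$, the difference $G_F-G_\R$ is the Poisson integral of $G_F$. For non-real $z\in X$ we split this integral at $|t-x|=\delta(x)$ and obtain
$$
G_F(z)\le C\br z^{-2}+C|y|/\delta(x)\le C\br z^{-2}.
$$
The function $\psi(z)=\log\bigl|(z^2+4)/(z^2+1)\bigr|$ is at least $c\br z^{-2}$ for $|y|\le1/4$. So $G_F\le C_1\psi$ q.e.\ on $X$, with some $C_1\ge1$. The function $G_F-C_1(\psi+\Gamma)$ is subharmonic and bounded above in $D$: the singularities at $\pm2i$ cancel, and at $\pm i$ it tends to $-\infty$. By the maximum principle, $G_F\le C_1(\psi+\Gamma)$ in $D$. Finally, $\psi^+\in L^1(\mu)$, because $\psi=O(|z|^{-2})$ at infinity and $w(\pm i)$ is finite. With \eqref{inD}, this gives $a(F)<\infty$.
\end{proof}

\begin{rmk}\label{quant}
If (b) holds and $\nu$ is the Riesz measure of $U$, then $U+G_F\nu$ is a harmonic majorant of $w$ in $\C\setminus F$. By \eqref{gapmass}, condition (a) therefore improves itself to the uniform estimate
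\begin{equation}\label{uniform}
a(F)\le C+K\,\PW(F)\qquad\text{for all Widom sets }F\supset E .
\end{equation}

Call $E$ \emph{power separated} if $|\lambda-\lambda'|\ge c\br\lambda^{-M}$ for distinct $\lambda,\lambda'\in E$, where $M\ge0$. If (b) holds for such a set with $K=1$, then the jumps of $n_1$ are at most $1$, so the zeros of $B$ are simple. The mean value inequality for $w+\log|(z-\lambda)/B|$ on a circle of radius $c'\br\lambda^{-M}$ then gives, at each zero $\lambda$,
\begin{equation}\label{residue}
|B'(\lambda)|^{-1}\le C\br\lambda^{C}e^{-w(\lambda)} .
\end{equation}
\end{rmk}

Given a log-convex weight $W$, we change $\log W$ by a bounded function so that $W=1$ on $[-4,4]$. Then
$$
w(z)=\log W(|z|)=\int\log^+|z/\zeta|\,d\mu(\zeta),
$$
where $\mu$ is a rotation invariant measure on $|\zeta|\ge4$. By Lemma \ref{green}(i), for every Widom set $F\supset E$,
\begin{equation}\label{radial}
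a(F)=\int g_F(|\zeta|)\,d\mu(\zeta)=\int\log W\,d\omega_F .
\end{equation}

\begin{proof}[Proof of Theorem \ref{DC}]
We may assume that $r_1\ge4$. Take $w=\log T(|z|)$. Then $a(F)=\sum g_F(r_n)$, and the two forms of the criterion agree by \eqref{radial} and Lemma \ref{green}(i). If $\sum1/r_n=\infty$ or $E=\R$, the assertion follows from Theorem A, with $F=\R$. We exclude these cases, so Theorem \ref{core} applies to $w$ and to its dilates.

Suppose that $0\ne\phi\in\mathcal C_E\{M_n\}$ is flat at a point, which we may take to be $0$. The Carleman transform $f$ of $\phi$ equals $\int_0^\infty\phi(t)e^{-itz}dt$ for $y<0$ and $-\int_{-\infty}^0\phi(t)e^{-itz}dt$ for $y>0$. It is analytic in the connected set $\C\setminus E$ and is not identically zero. Integration by parts gives $|z|^n|f(z)|\le CA^nM_nq(z)^{N+1}$ for all $n$, where we may assume $A\ge1$. Thus (d) holds for $w(z/A)$, and $\sum g_F(Ar_n)<\infty$ for every Widom set $F\supset E$. By Lemma \ref{green}(i), $\sum g_F(r_n)<\infty$.

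Conversely, suppose that all the integrals converge, and take $B$ from (c). We multiply $B$ by a high power of $z-\lambda$, $\lambda\in E$. Then $B$ has a zero, and
$$
|1/B(z)|\le CT(|z|)^{-1}\br z^{-2}\min(1,|y|)^{-N'} .
$$
The function
$$
\phi(t)=\Bigl(\int_{\R-i\eta}-\int_{\R+i\eta}\Bigr)\frac{e^{itz}}{B(z)}\,dz
$$
does not depend on $\eta>0$. It is the Fourier transform of the jump of $1/B$ across $\R$, which is a non-zero tempered distribution supported by $E$. Differentiating and taking $\eta=1/(1+|t|)$, we get $|\phi^{(n)}(t)|\le CM_n(1+|t|)^{N'}$. Letting $\eta\to\infty$, we get $\phi^{(n)}(0)=0$ for all $n$.
\end{proof}

We can now describe the spectra which give no improvement over Theorem A. Recall that $F$ is an \emph{Akhiezer--Levin set} if and only if $\int_\R G_F\,dx<\infty$; see \cite[Section 1]{BS}.

\begin{cor}
The following are equivalent.
\begin{enumerate}
\item No class $\mathcal C_E\{M_n\}$ with $\sum1/r_n<\infty$ is quasianalytic.
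\item Every Widom set containing $E$ is an Akhiezer--Levin set.
\item $E$ supports a non-zero tempered distribution whose Fourier transform vanishes on an interval.
\end{enumerate}
If $E$ is uniformly discrete, they hold exactly when its interior Beurling--Malliavin density is positive.
\end{cor}

\begin{proof}
By the Poisson formula, $rG_F(ir)\to1+\frac1\pi\int G_F\,dx$ as $r\to\infty$. If the limit is infinite, one can choose $r_n$ with $\sum1/r_n<\infty$ and $\sum G_F(ir_n)=\infty$. So (1) implies (2).

Condition (2) is (a) for $w=|y|$. Hence (b) holds with $K=1$ for $w=\e|y|$ and some $\e>0$, and $|1/B|\le e^{-\e|y|}q^4$. By the Paley--Wiener--Schwartz theorem, the Fourier transform of the jump of $1/B$ vanishes on $(-\e,\e)$. The jump is not zero, for otherwise $1/B$ would be a polynomial tending to zero along $i\R$. This proves (3).

If (3) holds, we convolve the Fourier transform with a smooth function of small support, and then with a function from Theorem A. This gives (1).

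If $E$ is uniformly discrete, then by \eqref{residue} the jump is a measure of polynomial growth. Multiplying it by the Fourier transform of a suitable test function, we get a non-zero finite measure with a spectral gap. By Mitkovski and Poltoratski \cite{MP}, a uniformly discrete set supports such a measure if and only if its interior density is positive.
\end{proof}

\bigskip
\subsection{The Bernstein problem on arbitrary closed sets.}

In this section $W$ is a log-convex weight, and $w$, $\mu$ are as in \eqref{radial}. We do not treat other weights. The annihilators of the polynomials must now be measures rather than distributions. We use the following result, in the form given in \cite[Section 2]{BS}; see also \cite{SY}.

\begin{thc}{\rm (de Branges \cite{deB})}
If the polynomials are not dense in $C_E(W)$, then there is a transcendental entire function $B$ of zero exponential type, with simple zeros $\lambda\in E$, such that for every polynomial $P$
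$$
\sum_\lambda\frac{W(\lambda)}{|B'(\lambda)|}<\infty,\qquad
\frac{P(z)}{B(z)}=\sum_\lambda\frac{P(\lambda)}{B'(\lambda)(z-\lambda)} .
$$
\end{thc}

We also use a standard consequence of convexity. If $m_n=\sup_{r>0}r^n/W(r)$, then
\begin{equation}\label{legendre}
W(r)/\br r\le r^n/m_n\le W(r)\qquad\text{for }n=\lfloor\mu(|\zeta|\le r)\rfloor .
\end{equation}

\begin{thm}\label{bern}
{\rm(i)} If $\int\log W\,d\omega_F=\infty$ for some Widom set $F\supset E$, then the polynomials are dense in $C_E(W^\e)$ for every $\e>0$.

{\rm(ii)} If the polynomials are dense in $C_E(W^\e)$ for every $\e>0$, then for some Widom set $F\supset E$
$$
\int\log W(x)\,\log\br x\,d\omega_F(x)=\infty .
$$
\end{thm}

Proposition \ref{sharp} shows that the factor $\log\br x$ cannot be reduced. It comes from the next lemma, which is proved in Section 3.

\begin{lem}\label{logloss}
Let $F$ be obtained from $\R$ by removing finitely many bounded open intervals, and put $g(t)=g_F(\max(|t|,4))$. Then, with an absolute constant $C$,
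$$
\int g(t)\,\omega(\zeta,dt,\C\setminus F)\le Cg_F(|\zeta|)\log|\zeta|,
\qquad|\zeta|\ge4,\ \zeta\notin\R .
$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{bern}]
(i) Suppose that the polynomials are not dense in $C_E(W)$. Let $B$ be given by Theorem C, and let $\Lambda$ be its zero set. Taking $P=z^n/m_n$ and using \eqref{legendre}, we get
$$
\log|B(z)|-\log\dist(z,\Lambda)\ge w(z)-\log\br z-C .
$$
Take $p$ from Lemma \ref{aver} with $c_\lambda=\br\lambda^{-2}$. The function $U=\log|B|+p$ has Riesz measure $\kappa$, and $U\ge w-3\log^+|z/4|-C$. For a Widom set $F\supset E$, the function $U+G_F\kappa$ is harmonic in $\C\setminus F$. We compare the least harmonic majorants at $i$, using \eqref{gapmass} and \eqref{radial}:
\begin{equation}\label{necessary}
\int\bigl(\log W(x)-3\log\br x\bigr)\,d\omega_F(x)\le\PW(F)+C,
\end{equation}
where $C$ does not depend on $F$. Since $\int\log\br x\,d\omega_F<\infty$, this inequality, applied to $W^\e$, proves (i).

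\smallskip
(ii) Suppose that all the integrals converge. Put $d\tilde\mu=\log|\zeta|\,d\mu\ge d\mu$ and $\tilde a(F)=\int G_F\,d\tilde\mu$. The function $\tilde w=\int\log^+|z/\zeta|\,d\tilde\mu$ is at most $w\log\br z$. Taking $F=\R$, we see that $\int|\zeta|^{-1}d\tilde\mu<\infty$. So Theorem \ref{core} applies to $\tilde w$, and \eqref{uniform} gives
\begin{equation}\label{tilde}
a(F)\le\tilde a(F)\le C_0+K\,\PW(F)
\end{equation}
for all Widom sets $F\supset E$.

Fix a small $\e>0$. Below, the constants $C$ are absolute, and the constants $C'$ depend only on $W$ and $\e$. We show that $|P(i)|$ is bounded over the real polynomials $P$ with $|P|\le W^\e$ on $E$. Then the polynomials are not dense in $C_E(W^{\e/2})$. Indeed, if polynomials $S$ approximated $1/(x-i)$ there, the polynomials $1-(x-i)S$ would tend to zero in $C_E(W^\e)$ and equal $1$ at $i$.

Let $m_n$ correspond to the weight $W^{3\e/2}$, and put
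$$
Q(z)=C'\sum_{n\ge0}\frac{z^{2n}}{(n+1)^2m_n^2}.
$$
Since $\mu(|\zeta|\le r)=O(r)$, \eqref{legendre} allows us to choose the constant so that $W^{2\e}\le Q\le C'W^{3\e}$ on $\R$. Given $P$ as above, put $\Psi=P^2-Q$. We may assume that $|\Psi(i)|\ge1$. The set $F=\{x\in\R:\Psi(x)\le0\}$ contains $E$ and has finitely many gaps, all bounded.

Let $h=w+G_F\mu$. Then $h(\pm i)=a(F)$, and by \eqref{loc}, $h\le Ca(F)$ for $|z|\le4$. Since $h\ge w$, the maximum principle in $\C\setminus F$ gives
\begin{equation}\label{Pbound}
\log|P|\le\tfrac32\e h+C',\qquad\text{and hence}\qquad\log|\Psi|\le3\e h+C' .
\end{equation}

We estimate $\PW(F)$ by counting the zeros $z_j$ of $\Psi$. Let $g$ be as in Lemma \ref{logloss}. We have $G_F\le Cg$ on $\R$. For $|x|\ge4$ this is Lemma \ref{green}(i). For $|x|<4$ it follows from the maximum principle for $G_F+\frac12\log|z^2+1|$, since $g_F(4)\ge g_\R(4)>0$. The function $g$ is non-increasing in $|t|$, and the endpoints of the gaps are zeros of $\Psi$. Therefore
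$$
\PW(F)\le Cg_F(4)+C\sum_jg(|z_j|).
$$

Put $L(r,\zeta)=\log^+\bigl(r/\max(|\zeta|,4)\bigr)$. By \eqref{Pbound}, the inequality $|\Psi(i)|\ge1$, and the Poisson formula, the mean of $\log|\Psi|$ over $|z|=4$ is at least $-C\e a(F)-C'$. Jensen's formula, applied to $\log|\Psi|$ and to $h$, now gives
$$
\sum_jL(r,z_j)\le3\e\int L(r,t)\,d\mu^F(t)+C\e a(F)+C' .
$$
We put $r=|x|$ and integrate against $\omega_F$. By Lemmas \ref{green}(i) and \ref{logloss},
$$
\sum_jg(|z_j|)\le3\e\int g\,d\mu^F+C\e a(F)+C'\le C\e\tilde a(F)+C' .
$$
Also $g_F(4)\le\e a(F)+C'$, because $\log^+|x/4|\le\e w(x)+C'$. Thus $\PW(F)\le C\e\tilde a(F)+C'$. If $CK\e\le1/2$, then \eqref{tilde} bounds $a(F)$ independently of $P$, and \eqref{Pbound} bounds $|P(i)|$.
\end{proof}

The logarithmic factor does not affect the critical exponent, which is therefore determined for every $E$.

\begin{cor}
Put
$$
\rho(E)=\inf_F\,\sup\Bigl\{\rho\ge0:\int|x|^\rho\,d\omega_F<\infty\Bigr\},
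$$
where $F$ runs over the Widom sets containing $E$. The polynomials are dense in $C_E(\exp|x|^\rho)$ for $\rho>\rho(E)$, and are not dense for $0<\rho<\rho(E)$.
\end{cor}

\begin{proof}
Apply (i) in the first case. In the second case, apply (ii) to $\exp|x|^{\rho'}$ with $\rho<\rho'<\rho(E)$, and note that non-density passes to smaller weights.
\end{proof}

For power separated sets there is no logarithmic loss. Moreover, the coefficient $1$ in front of Widom's sum in \eqref{necessary} is exact.

\begin{thm}\label{sep}
Let $E$ be power separated. The polynomials are dense in $C_E(\br x^{-s}W)$ for every $s>0$ if and only if, for every $s>0$,
\begin{equation}\label{supF}
\sup_F\Bigl[\int\log\bigl(\br x^{-s}W(x)\bigr)\,d\omega_F(x)-\PW(F)\Bigr]=\infty,
\end{equation}
where $F$ runs over the Widom sets containing $E$. In particular, the converse to Theorem {\rm\ref{bern}(i)} holds for such $E$.
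\end{thm}

\begin{proof}
Remove from $\mu$, in a rotation invariant way, the $s$ units of mass nearest to the origin. The remaining measure defines a log-convex weight $e^{w_s}$ with $w_s=w-s\log\br z+O(1)$. Inequality \eqref{necessary} for these weights proves the ``if'' part.

Suppose that the supremum in \eqref{supF} is finite for some $s$. Let $M$ be the separation exponent, and put $s'=s+2M+8$. Apply Lemma \ref{sweep} to $w_{s'}$, with $F_0=F^0$, $K=1$, and with all the gaps of $E$ in $\mathcal A$. By Lemma \ref{cores},
$$
\PW(F_n)\le C+\sum_{j\le n}\int G_{F_n}\,d\sigma_j+\sum_{j\le n}\osc_{I_j}G_{F_n}.
$$
On $\R$ we have $G_{F_n}=\int\ell_t\,d\omega_{F_n}(t)$, where $\ell_t(x)=\log\bigl(|x-t|/|x-i|\bigr)$; see \eqref{riesz} below. The measure $\omega_{F_n}$ is carried by the remaining cores. By power separation, a point $t$ of a core is at distance at least $d=c\br t^{-M-2}\le1$ from every other gap. The variation of $\ell_t$ outside $(t-d,t+d)$ is at most $2\log(\br t^2/d)$. Therefore
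$$
\sum_{j\le n}\osc_{I_j}G_{F_n}\le(2M+8)\int\log\br t\,d\omega_{F_n}(t)+C .
$$
It follows that
$$
v_n\le\int w_s\,d\omega_{F_n}-\PW(F_n)+C\le C .
$$

Thus (b) holds for $w_{s'}$ with $K=1$. By Remark \ref{quant}, we get a function $B$ with simple zeros in $E$ which satisfies \eqref{residue} for $w_{s'}$. There are arbitrarily large circles $|z|=r$ at distance at least $cr^{-M}$ from $E$. By \eqref{submean}, $1/B$ decays on them faster than any power of $r$. So $B$ has zeros, and by the residue theorem the measure $\sum\delta_\lambda/B'(\lambda)$ annihilates the polynomials. By \eqref{residue}, it is a bounded functional on $C_E(\br x^{-s''}W)$ for large $s''$. This proves the ``only if'' part.

Finally, suppose that $\int\log W\,d\omega_F<\infty$ for all Widom sets $F\supset E$. By \eqref{uniform}, the supremum in \eqref{supF} is finite for $W^{1/K}$. Hence the polynomials are not dense in $C_E(W^{1/(2K)})$.
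\end{proof}

This settles Mandelbrojt's problem on lacunary Fourier series for every spectrum, for the classes satisfying the usual condition of stability under differentiation.

\begin{cor}
Let $E\subset\Z$ be infinite, and let $M_{n+1}\le C^{n+1}M_n$. The class of periodic functions with spectrum in $E$ and $|\phi^{(n)}|\le C_\phi A_\phi^nM_n$ is quasianalytic if and only if, for every $A>0$,
$$
\sup_F\Bigl[\int\log T(x/A)\,d\omega_F(x)-\PW(F)\Bigr]=\infty,
$$
where $F$ runs over the Widom sets containing $E$.
\end{cor}

\begin{proof}
We have $|x|T(x/C)\le CT(x)$, so powers of $\br x$ can be absorbed by changing $A$. A series $\sum c_\lambda e^{i\lambda t}$ belongs to the class exactly when $\sum|c_\lambda|T(\lambda/A)<\infty$ for some $A$. It is flat at $0$ exactly when $\sum c_\lambda\delta_\lambda$ annihilates the polynomials. It remains to apply Theorem \ref{sep}.
\end{proof}

Our last result shows that for general sets the two parts of Theorem \ref{bern} cannot be brought closer.

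\begin{pro}\label{sharp}
There is a closed set $E$ with the following property. For every continuous function $\ell\ge1$ with $\ell(x)=o(\log|x|)$, there is a log-convex weight $W$ such that the polynomials are dense in $C_E(W^\e)$ for all $\e>0$, while $\int\ell\log W\,d\omega_F<\infty$ for every Widom set $F\supset E$.
\end{pro}

\begin{proof}
Let $B(z)=\prod_{n\ge1}(1-z/n^3)$. Then $\log|B(z)|\le C|z|^{1/3}$. By Hardy's formula (see \cite[Section 2]{BS}),
$$
|B(x)|\asymp x^{-1/2}\,|\sin\pi x^{1/3}|\,\exp\bigl(\pi x^{1/3}/\sqrt3\bigr),\qquad x\ge1 .
$$
Put $x_0=0$ and $x_n=(n+\frac12)^3$ for $n\ge1$. Fix $\gamma$ with $0<\gamma<\inf_{n\ge0}|B(x_n)|$, and set $E=B^{-1}[-\gamma,\gamma]$.

At $x_0,\dots,x_N$, the $N$-th partial product alternates in sign and is at least $|B|$ in modulus. By Hurwitz's theorem, $B$ takes each value in $[-\gamma,\gamma]$ once in each interval $(x_{n-1},x_n)$, and nowhere else. So $E$ consists of one interval around each point $n^3$, and $t_0=\min E>0$. Also, $\dist(x_n,E)\to\infty$.

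We first estimate the harmonic measures. The function
$$
u(z)=\frac1\pi\int_0^\pi\log\bigl|2B(z)/\gamma-2\cos\theta\bigr|\,d\theta
=u(0)+\int\log|1-z/t|\,d\tau(t)
$$
is at least $\log^+|B/\gamma|$. Here $\tau$ is supported by $E$ and has mass $1$ on each component. Put
$$
d\nu=\log(t/t_0)\,d\tau+C_1\,d(t^{1/3})\quad\text{on }(0,\infty),\qquad
U=C_2+\int\log|1-z/t|\,d\nu(t).
$$
The measure $\nu$ has bounded mass on the gaps of $E$. Since $\tau[0,t]\le Ct^{1/3}$, for $x\ge t_0$ we have
$$
\int\log|1-x/t|\,\log(t/x)\,d\tau(t)=O(x^{1/3});
$$
note that the kernel is bounded near $t=x$. Moreover, $\int_0^\infty\log|1-x/t|\,d(t^{1/3})=\pi x^{1/3}/\sqrt3$. So for large $C_1$ and $C_2$,
$$
U(z)\ge U(|z|)\ge u(|z|)\log^+(|z|/t_0)\ge0 .
$$
Let $F\supset E$ be a Widom set. By \eqref{gapmass}, $U+G_F\nu$ is a non-negative harmonic function in $\C\setminus F$. It is at least $cn\log n$ on $|z|=x_n$. By the maximum principle, $\omega_F(|x|>r)\le C_Fr^{-1/3}/\log r$, and hence
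\begin{equation}\label{tail}
\int\log^+(|x|/r)\log|x|\,d\omega_F(x)\le C_Fr^{-1/3},\qquad r\ge4 .
\end{equation}

Choose $4\le\rho_1<\rho_2<\cdots$ such that each $e\rho_k$ is one of the $x_n$, and $\ell(x)\le k^{-3}\log|x|$ for $|x|\ge\rho_k$. Put
$$
\log W(x)=\sum_{k\ge1}k\rho_k^{1/3}\log^+(|x|/\rho_k).
$$
By \eqref{tail}, $\int\ell\log W\,d\omega_F\le C_F\sum k^{-2}<\infty$.

Now let a measure $\sigma$ on $E$ annihilate the polynomials, with $\int W^\e\,d|\sigma|<\infty$. Put $f(z)=\int(z-t)^{-1}d\sigma(t)$. Then $z^nf(z)=\int t^n(z-t)^{-1}d\sigma(t)$. So \eqref{legendre} gives $|f|\le C\rho_k\exp(-\e k\rho_k^{1/3})$ on $|z|=e\rho_k$. For every integer $N\ge1$, the entire function
$$
\int\frac{B(z)^N-B(t)^N}{z-t}\,d\sigma(t)=B(z)^Nf(z)-\int\frac{B(t)^N}{z-t}\,d\sigma(t)
$$
tends to zero on these circles, and hence vanishes. Therefore $|f(x)|\le C(\gamma/B(x))^N$ for $x<0$. Letting $N\to\infty$, we get $f=0$, and so $\sigma=0$.
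\end{proof}

\bigskip
\subsection{Estimates of Green functions in slit domains.}

It remains to prove Lemmas \ref{green}, \ref{cores}, \ref{aver} and \ref{logloss}. The function $G_F$ is bounded near infinity, so it is subharmonic on the sphere punctured at $\pm i$. The Riesz formula gives $\int\log\br t\,d\omega_F<\infty$ and
\begin{equation}\label{riesz}
G_F(z)=\int\log|z-t|\,d\omega_F(t)-\tfrac12\log|z^2+1|+G_F(\infty).
\end{equation}

\begin{proof}[Proof of Lemma \ref{green}]
First we check that $G_F(\infty)=0$. If $G_F(\infty)=2c>0$, then the set $\{G_F\le c\}$ is thin at infinity. So is its union with $F$, which differs from it by a polar set. A plane set thin at infinity misses arbitrarily large circles $|z|=r$ \cite[Section 7.3]{AG}. Since $F$ is unbounded, infinitely many gaps then contain points where $G_F>c$. This contradicts $\PW(F)<\infty$.

Averaging \eqref{riesz} over $|z|=r$, we get the identity in (i). The estimates in (i) follow from Harnack's inequality and \eqref{loc} in the annulus $r/2<|z|<4r$.

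To prove (ii), put $F(R)=F\cap[-R,R]$. As $R\to\infty$, the functions $G_{F(R)}$ decrease to a function which is subharmonic on the punctured sphere, harmonic in $\C\setminus(F\cup\{\pm i\})$, and zero q.e.\ on $F$. This limit is $G_F$, so $G_{F(R_0)}(\infty)<\e$ for some $R_0$. By upper semicontinuity, $G_{F'}\le G_{F(R_0)}\le\e$ for $|z|\ge R$, if $R$ is large. The difference $G_{F'}-G_F$ is bounded and harmonic in $\C\setminus F$, with boundary values at most $\e$ q.e. Hence it is at most $\e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cores}]
We use the variable $\theta=2\arctan z$. On $\R$, formula \eqref{riesz} represents $G_F$ as a constant plus an average of the functions $\log|\sin\frac12(\theta-\theta')|$. So $G_F$ is concave in $\theta$ on each gap of $F$. Since it is non-negative, the first assertion follows.

For the second, rescale $\theta$ so that $I=(-3,3)$ and $I^*=[-1,1]$. The function $G_F$ is positive and harmonic in the vertical strip over $I$ slit along $I^*$, and it vanishes on $I^*$. By Harnack's inequality on $|\theta|=2$ and the maximum principle,
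$$
G_F\ge c\,G_F(\pm2)\log\bigl|\theta+\sqrt{\theta^2-1}\bigr|,\qquad|\theta|\le2 .
$$
Comparing the normal derivatives on $I^*$, we get $\omega_F(I^*)\ge cG_F(\pm2)$. By concavity, $\sup_IG_F\le2\max G_F(\pm2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{aver}]
Let $s_\lambda$ be independent random variables, uniformly distributed on $[0,1]$. Put
$$
m(z)=\sum_\lambda\frac{s_\lambda c_\lambda}{\lambda-z},\qquad p(z)=\mathbb E\log|m(z)| .
$$
For complex $\alpha,\beta$ we have $\int_0^1\log|s\alpha+\beta|\,ds\ge\log\bigl(|\alpha|/(2e)\bigr)$. Integrating first in a single $s_\lambda$, we obtain the lower bound for $p$. Together with the bound $|m|\le\sum c_\lambda/|z-\lambda|$, it allows us to take the Laplacian under the expectation. Almost surely, $m$ has a simple pole at each $\lambda$, has no non-real zeros, and satisfies $m'>0$ on each gap of $\Lambda$. We take for $\kappa$ the expectation of the counting measure of its zeros.
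\end{proof}

\begin{proof}[Proof of Lemma \ref{logloss}]
We use an inequality of Benedicks \cite[Lemma 7]{Ben}, in the form proved in \cite[Section 3]{BS}. Let $S$ be an open square with center $x\in\R$ and sides parallel to the axes, and let $H$ be the union of its horizontal sides. Then
\begin{equation}\label{ben}
\omega(x+iy,\partial S,S\setminus F)\le2\,\omega(x+iy,H,S\setminus F),\qquad x+iy\in S\setminus F .
\end{equation}
Isolated points of $F$ play no role here.

For $r\ge4$ put $\varphi(z)=\omega(z,[-r,r],\C\setminus F)\le1$. We claim that
\begin{equation}\label{bhp}
g_F(r)\varphi(z)\le CG_F(z),\qquad|z|\ge2r .
\end{equation}
By the maximum principle, it suffices to consider $|z|=2r$. If $|y|\ge r/4$, then $G_F(z)\ge cg_F(r)$ by Harnack's inequality and Lemma \ref{green}(i). If $|y|<r/4$, take the square $S$ with center $x$ and side $r/2$. Its closure misses $[-r,r]$ and $\pm i$, and $G_F\ge cg_F(r)$ on $H$. By \eqref{ben},
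$$
\varphi(z)\le2\,\omega(z,H,S\setminus F)\le CG_F(z)/g_F(r),
$$
which proves \eqref{bhp}.

Now split the integral at $|t|=r$, for $r=4,8,16,\ldots$ with $r\le|\zeta|/2$. By \eqref{bhp} and Lemma \ref{green}(i), each of the $O(\log|\zeta|)$ bounded pieces contributes at most $CG_F(\zeta)\le Cg_F(|\zeta|)$. On the remaining piece, $g(t)\le Cg_F(|\zeta|)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} G.~Alpan, M.~Zinchenko, \emph{A four-way Szeg\H o theorem for $L^p$ extremal polynomials on subsets of $\R$}, arXiv:2608.17321.

\bibitem{AG} D.~H.~Armitage, S.~J.~Gardiner, \emph{Classical potential theory}, Springer, London, 2001.

\bibitem{Ben} M.~Benedicks, \emph{Positive harmonic functions vanishing on the boundary of certain domains in $\R^n$}, Ark. Mat. {\bf 18} (1980), 53--72.

\bibitem{BS98} A.~Borichev, M.~Sodin, \emph{The Hamburger moment problem and weighted polynomial approximation on discrete subsets of the real line}, J. Anal. Math. {\bf 76} (1998), 219--264.

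\bibitem{BS} A.~Borichev, M.~Sodin, \emph{Krein's entire functions and the Bernstein approximation problem}, Illinois J. Math. {\bf 45} (2001), 167--185.

\bibitem{deB} L.~de~Branges, \emph{The Bernstein problem}, Proc. Amer. Math. Soc. {\bf 10} (1959), 825--832.

\bibitem{CSZ} J.~S.~Christiansen, B.~Simon, M.~Zinchenko, \emph{Asymptotics of Chebyshev polynomials, I: subsets of $\R$}, Invent. Math. {\bf 208} (2017), 217--245.

\bibitem{GS} B.~Gustafsson, M.~Sakai, \emph{Properties of some balayage operators, with applications to quadrature domains and moving boundary problems}, Nonlinear Anal. {\bf 22} (1994), 1221--1245.

\bibitem{Kha} B.~N.~Khabibullin, \emph{Sets of uniqueness in spaces of entire functions of a single variable}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 55} (1991), 1101--1123.

\bibitem{Koo66} P.~Koosis, \emph{Weighted polynomial approximation on arithmetic progressions of intervals or points}, Acta Math. {\bf 116} (1966), 223--277.

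\bibitem{Koo} P.~Koosis, \emph{The logarithmic integral}, I, II, Cambridge University Press, 1988, 1992.

\bibitem{Lev} B.~Ya.~Levin, \emph{Density of some systems of functions, quasianalyticity and subharmonic majorants}, Zap. Nauchn. Sem. LOMI {\bf 170} (1989), 102--156; English translation in J. Soviet Math. {\bf 63} (1993), 171--201.

\bibitem{LL} B.~Levin, M.~Lifshits, \emph{Quasi-analytic functions represented by Fourier series}, Mat. Sb. {\bf 9(51)} (1941), 693--711.

\bibitem{LP} L.~Levine, Y.~Peres, \emph{Scaling limits for internal aggregation models with multiple sources}, J. Anal. Math. {\bf 111} (2010), 151--219.

\bibitem{Man} S.~Mandelbrojt, \emph{S\'eries de Fourier et classes quasi-analytiques de fonctions}, Gauthier-Villars, Paris, 1935.

\bibitem{MP} M.~Mitkovski, A.~Poltoratski, \emph{P\'olya sequences, Toeplitz kernels and gap theorems}, Adv. Math. {\bf 224} (2010), 1057--1070.

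\bibitem{Pol} A.~Poltoratski, \emph{Bernstein's problem on weighted polynomial approximation}, arXiv:1110.2540.

\bibitem{SY97} M.~Sodin, P.~Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. {\bf 7} (1997), 387--435.

\bibitem{SY} M.~Sodin, P.~Yuditskii, \emph{Another approach to de~Branges' theorem on weighted polynomial approximation}, Israel Math. Conf. Proc. {\bf 11} (1997), 221--227.

\bibitem{Wid} H.~Widom, \emph{$H_p$ sections of vector bundles over Riemann surfaces}, Ann. of Math. {\bf 94} (1971), 304--324.

\end{thebibliography}
\end{document}
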